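\documentclass[12pt]{article}

\usepackage{fullpage}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{xspace,enumerate}
\usepackage[utf8]{inputenc}
\usepackage{algorithm,algorithmicx,algpseudocode}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\WNN}{\textsf{Wasserstein Near Neighbour}\xspace}
\newcommand{\CNN}{\textsf{Convex Near Neighbour}\xspace}

\title{Near neighbours under bottleneck and Wasserstein distances: Convexity suffices}
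\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In near neighbour search under the $p$-Wasserstein distance, we store $n$ multisets of $s$ points each and, given another multiset, must find a stored one that can be matched to it cheaply. The case $p=2$ is the quadratic transport cost, and $p=\infty$ is the bottleneck distance. For $p>1$, the published data structures with polynomial space and sublinear query time lose a factor polynomial in $s$. We achieve the factor $\Oh(\log\log s)$, uniformly in $p\in[1,\infty]$, with space $n^{1+\eps}$ and query time $n^{\eps}$, up to factors polynomial in the size of one multiset. The construction needs neither an embedding nor a norm. It works for every reflexive and symmetric notion of nearness that is defined by a small linear program. For the bottleneck distance, we show that the factor is optimal among list-based indexes.
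\end{abstract}

\section{Introduction}\label{sec:intro}
Shapes, images, documents and persistence diagrams are often represented as multisets of points, and are then compared by the cost of the best matching. Formally, for multisets $x=\{x_1,\dots,x_s\}$ and $y=\{y_1,\dots,y_s\}$ in a ground space with metric $\varrho$, the \emph{$p$-Wasserstein distance} is
\[W_p(x,y)=\min_{\sigma}\Big(\frac1s\sum_{i=1}^s\varrho(x_i,y_{\sigma(i)})^p\Big)^{1/p},\]
where $\sigma$ ranges over the permutations. For $p=\infty$, the mean becomes a maximum and we get the \emph{bottleneck distance}.

\begin{problem}[\WNN]\label{pr:wnn}
Preprocess $n$ multisets of size $s$ and a radius $r$ for the following queries. Given a multiset $y$ such that $W_p(x,y)\le r$ for some stored $x$, return a stored $x'$ with $W_p(x',y)\le cr$. We call $c$ the approximation factor.
\end{problem}

Most previous work concerns $p=1$, the Earth Mover's Distance. Charikar~\cite{Cha} and Indyk and Thaper~\cite{IT} obtained logarithmic factors on finite and on low-dimensional ground spaces by embedding $W_1$ into $\ell_1$. In high dimension, Andoni, Indyk, and Krauthgamer~\cite{AIK} achieved $c=\Oh(\log^2 s)$, which Jayaram, Waingarten, and Zhang~\cite{JWZ} improved to $\tilde\Oh(\log s)$.

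For $p>1$, the distance is not induced by a norm, and much less is known. Andoni, Naor, and Neiman~\cite{ANN} pointed out the lack of any non-trivial near neighbour algorithm for $W_2$. They showed that, already over $\R^3$, this distance has no constant-size sketch with constant approximation. For the bottleneck distance between persistence diagrams, Fasy et al.~\cite{Fasy} obtained a constant factor in space exponential in $s$. The inequalities $W_1\le W_p\le s^{1-1/p}W_1$ and~\cite{JWZ} give $c=\tilde\Oh(s^{1-1/p})$. Beyond dimension one, we know of no published solution for any fixed $p>1$ with polynomial space, sublinear query time and $c=s^{o(1)}$. We show that a doubly logarithmic factor is possible.

\begin{theorem}\label{th:main}
Let $\eps\in(0,1)$ be a constant, $p\in[1,\infty]$, and $s,N\ge4$. The \WNN problem has the following solutions, which answer each query correctly with high probability.
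\begin{enumerate}[1)]
\item For any ground metric on $N$ points: factor $\Oh(\log\log(N\log s))$, space and preprocessing time $n^{1+\eps}(N\log s)^{\Oh(1)}$, and expected query time $n^{\eps}(N\log s)^{\Oh(1)}$.
\item For the ground spaces $\ell_1^d$ and $\ell_2^d$: factor $\Oh(\log\log s)$, space and preprocessing time $n^{1+\eps}(sd)^{\Oh(1)}$, and expected query time $n^{\eps}(sd)^{\Oh(1)}$.
\end{enumerate}
The hidden constants, including the exponents, depend only on $\eps$.
\end{theorem}

In the first solution, multisets are given by their multiplicities, so it also handles weighted histograms. The second one extends to persistence diagrams. Both follow from Theorem~\ref{th:convex}, which only assumes that the near pairs form a convex set described by a small linear program. The polynomial factors are large, and we make no claim of practicality.

Our approach has a parallel in the algorithm of Gourdel, Kociumaka, Radoszewski, and Starikovskaya~\cite{GKRS} for the longest common substring with approximately $k$ mismatches. It hashes strings by sampled coordinates and profits from either outcome: few collisions can all be inspected, and among many collisions a typical one is a close pair. We prove a dichotomy of this kind for transport distances. Either sampling one more coordinate thins out the current candidates, or most of them are close together and one of them can stand for the rest. The coordinates of the input are useless here, as two near multisets may be disjoint. We therefore first move each input a few steps towards the mean of the data. If this is impossible, then the dual of a convex program tells us how to sample. If it remains possible for a doubly logarithmic number of steps, then convexity forces the inputs to be close.

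The bottleneck distance on a line contains every bounded subset of $\ell_\infty^s$. Hence, a better factor for $p=\infty$ would improve on Indyk's bound for $\ell_\infty$~\cite{Indyk}. We also give an unconditional lower bound in a model that contains our first solution. A \emph{list-based index} consists of a bit string, called the router, and of lists of stored items. A query reads the router, chooses some lists, and returns an item from one of them. Its cost is the total length of the chosen lists.

\begin{fact}\label{fact:lower}
Let $K\ge1$ and $\delta\in(0,1)$ be constants and $s\ge\log^2n$. Consider a randomised list-based index for $W_\infty$ on the real line, with a router of at most $n^{1-\delta}$ bits, at most $n^K$ lists, expected cost at most $n^{1-\delta}$ for every query, and success probability at least $2/3$. Its approximation factor is $\Omega(\log\log s)$.
\end{fact}

We do not know whether our factor is optimal for a fixed finite $p$.

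\subparagraph*{Related work.}
Hashing by sampled coordinates goes back to Indyk and Motwani~\cite{IM}. Alternating between removing clusters and hashing is the basis of data-dependent hashing~\cite{AR,ANNRW}. Recent developments of that approach, for $\ell_p$ and for the edit distance, appear in~\cite{Bao,AN}. We turn samples into buckets by thresholding, as in locality-sensitive filtering~\cite{ALRW,AK}, and the link between such filters and hypercontractivity is known from~\cite{PTW,ALRW,AK}. Raising an exponent in small steps is the method of Gross~\cite{Gross}, and averaging along a random walk is central to Naor's average John theorem~\cite{Naor}. Our reduction from high dimension to a sampled ground set is inspired by the treatment of dense and sparse regions in~\cite{JWZ}. The hard distribution behind Fact~\ref{fact:lower} is a variant of the one used for $\ell_\infty$ in other models~\cite{ACP,KP}.

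\section{Preliminaries}\label{sec:prelim}
Let $\Delta_N$ be the set of probability vectors in $\R^N$. Inequalities between vectors are coordinatewise, and a scalar added to a vector is added to each coordinate. We fix
\[\theta=\eps/25\qquad\text{and}\qquad\omega=(1+\theta)/2.\]

\subparagraph*{Transport distances.}
We identify a multiset with the uniform distribution on its elements. Replacing permutations with couplings extends $W_p$ to a metric on all finitely supported distributions; see~\cite{Villani}.

\subparagraph*{Convex nearness relations.}
A \emph{convex nearness relation} is a reflexive and symmetric relation $\sim$ on $\Delta_N$ such that $x\sim y$ holds if and only if $(x,y,z)\in\mathcal P$ for some $z$, where $\mathcal P$ is a bounded polyhedron given by linear inequalities. We write $x\sim_k y$ if $x=x^0\sim x^1\sim\dots\sim x^k=y$ for some $x^0,\dots,x^k\in\Delta_N$. Two such chains can be averaged term by term, so $\sim_k$ is again a convex nearness relation.

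Let $m\ge N$ bound the bit length of the description of $\mathcal P$ and of each input vector. In particular, the non-zero coordinates of the inputs are at least $2^{-m}$. We may assume that $m$ exceeds any given constant. A polytope is \emph{small} if it is given as a projection of a polyhedron with $m^{\Oh(1)}$ variables and inequalities, among them explicit bounds on all the variables. A computation on a set $S$ of inputs is \emph{fast} if it is deterministic and takes $|S|(m\log n)^{\Oh(1)}$ time.

\subparagraph*{Multiplicative weights.}
We use the following standard consequence of the multiplicative weights method.

\begin{lemma}[see~\cite{AHK}]\label{lm:mw}
Let $h_1,\dots,h_M$ be convex functions from a compact convex set $\mathcal C$ to $[-V,V]$, and let $0<\xi\le V$. By minimising $\Oh(V^2\xi^{-2}\log(2M))$ convex combinations of these functions over $\mathcal C$, we can find either $v\in\mathcal C$ with $h_i(v)\le\xi$ for all $i$, or $\alpha\in\Delta_M$ with $\min_{v\in\mathcal C}\sum_i\alpha_ih_i(v)\ge\xi/2$.
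\end{lemma}

\subsection{Truncated powers}
For $\beta\in(0,1)$, $\Lambda>0$ and $u\ge0$, define
\begin{equation}\label{eq:phi}
\Phi_{\beta,\Lambda}(u)=\frac1\beta\max_{0\le g\le\Lambda}\big(gu-(1-\beta)g^{1/(1-\beta)}\big).
\end{equation}
The maximum is attained at $g=\min\{\Lambda,u^{(1-\beta)/\beta}\}$. Thus $\Phi_{\beta,\Lambda}(u)=u^{1/\beta}$ up to $u_0=\Lambda^{\beta/(1-\beta)}$, and from there the function continues linearly with slope $\Lambda/\beta$. It is convex and increasing, it vanishes at $0$, and it is at most $\min\{u^{1/\beta},\Lambda u/\beta\}$. We associate with $\beta$ the numbers
\[\lambda=\min\{\beta,1-\beta\},\qquad \beta'=\beta-\theta\lambda,\qquad \lambda_1=\beta-\lambda\omega .\]

\begin{lemma}\label{lm:pointwise}
Let $u\ge0$ and $0\le g\le\Lambda/4$, and put $a=\Phi_{\beta,\Lambda}(u)$ and $b=g^{1/(1-\beta')}$. Then
\[gu-(1-\beta')b-\beta'\le\lambda\big((ab)^\omega-1-\omega(b-1)\big)+\lambda_1(a-1).\]
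\end{lemma}
\begin{proof}
Let $\lambda_2=1-\beta'-\lambda\omega$. We have $\lambda_1\ge\beta/4$, $\lambda_2\ge0$ and $\lambda+\lambda_1+\lambda_2=1$. The claim rearranges to $gu\le\lambda(ab)^\omega+\lambda_1a+\lambda_2b$. For $u\le u_0$, this is the weighted AM--GM inequality, because
\[gu=a^\beta b^{1-\beta'}=\big((ab)^\omega\big)^\lambda a^{\lambda_1}b^{\lambda_2}.\]
Beyond $u_0$, the left side grows with slope $g\le\Lambda/4$, and the right side with slope at least $\lambda_1\Lambda/\beta\ge\Lambda/4$.
\end{proof}

\section{\WNN}\label{sec:wnn}
We derive Theorem~\ref{th:main} from a solution to a more general problem.

\begin{problem}[\CNN]
Preprocess a convex nearness relation and $n$ vectors of $\Delta_N$ for the following queries. Given $y\in\Delta_N$ such that $x\sim y$ for some stored $x$, return a stored $x'$ with $x'\sim_c y$.
\end{problem}

\begin{theorem}\label{th:convex}
The \CNN problem can be solved for $c=\Oh(\eps^{-1}\log\log m)$, with space and preprocessing time $n^{1+\eps}m^{\Oh(1)}$ and expected query time $n^\eps m^{\Oh(1)}$. Each query is answered correctly with probability at least $1-1/n$.
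\end{theorem}

The proof is in Sections~\ref{sec:structure} and~\ref{sec:dichotomy}. We first show how to apply the theorem.

\begin{proof}[Proof of Theorem~\ref{th:main}, part 1)]
For $p<\infty$, allow a pair $(a,b)$ of ground points if $(\varrho(a,b)/r)^p\le s$, and give it the cost $\lfloor(\varrho(a,b)/r)^p\rfloor$. For $p=\infty$, allow the pairs with $\varrho(a,b)\le r$, at cost $0$. Let $x\sim y$ if some coupling of $x$ and $y$ uses only allowed pairs and has cost at most $1$. This is a convex nearness relation with $m=(N\log s)^{\Oh(1)}$.

If two multisets of size $s$ are at distance at most $r$, then their optimal matching uses only allowed pairs and costs at most $1$, so they are related. Conversely, $x\sim y$ implies $W_p(x,y)\le2r$ for all $x,y\in\Delta_N$. By the triangle inequality, $x'\sim_cy$ implies $W_p(x',y)\le2cr$.
\end{proof}

For part 2), we need only the following property of the ground space. For each $t>0$, there is an efficiently computable random function $h$ such that
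\begin{equation}\label{eq:lsh}
\Pr[h(a)\ne h(b)]\le3\varrho(a,b)/t,\qquad\text{and}\qquad\Pr[h(a)=h(b)]\le1/2\ \text{ if }\varrho(a,b)\ge t.
\end{equation}
In $\ell_1^d$, take a randomly shifted grid of side $t$. Its collision probability is $\prod_j\max\{0,1-|a_j-b_j|/t\}$, which lies between $1-\varrho(a,b)/t$ and $e^{-\varrho(a,b)/t}$. In $\ell_2^d$, apply the one-dimensional grid to a standard Gaussian projection~\cite{DIIM}. This separates $a$ and $b$ with probability at most $\varrho(a,b)/t$, and far points collide with probability at most $1/\sqrt{2\pi}$.

\begin{proof}[Proof of Theorem~\ref{th:main}, part 2)]
Let $C=96/\eps$, and let $G$ be the least power of two with $G\ge(2s^3)^{4/\eps}$. Concatenate $2\log_2G+2$ independent functions satisfying~\eqref{eq:lsh}. Points at distance at least $t$ then collide with probability at most $1/(4G^2)$. Points at distance at most $t/C$ collide with probability at least $G^{-24/C}=G^{-\eps/4}$. Let $\mathcal E=\{2^jr:0\le j\le\lceil\log_2s\rceil\}$, so that $|\mathcal E|\le s$.

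We build a tree whose root holds all the multisets. A node holding a set $S$ has two components.

First, we sample $2Gs$ members of $S$ independently and let $Z$ be the set of their points. For a multiset $x$, let $\tilde x$ be obtained by moving each point to its closest point of $Z$, and let $\res(x)$ be the $p$-mean of the distances moved. The function $\res$ is $1$-Lipschitz with respect to $W_p$, and $W_p(x,\tilde x)\le\res(x)$. We store $\{\tilde x:x\in S,\ \res(x)\le3Cr\}$ in the structure of part 1), with ground set $Z$, radius $(6C+2)r$ and exponent $\eps/3$. If $\res(y)\le(3C+1)r$, a query $y$ asks this structure about $\tilde y$. As $|Z|=s^{\Oh(1)}$, any answer comes from a multiset within distance $\Oh(r\log\log s)$ of $y$.

Second, we draw $e\in\mathcal E$ uniformly, together with a concatenated hash function for $t=Ce$. Each member of $S$ picks one of its points at random and goes to the child named by the hash of that point. Children with more than $|S|/G$ members are discarded. A query picks one child in the same way.

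Fix $x\in S$ and $y$ with $W_p(x,y)\le r$, numbered so that matching $x_i$ to $y_i$ is optimal. We show by induction that the query succeeds in the subtree with probability at least $\frac14|S|^{-\eps/2}$. Let $e_i$ be the least element of $\mathcal E$ that is at least $\varrho(x_i,y_i)$. Since $e_i\le r+2\varrho(x_i,y_i)$, the $p$-mean of the numbers $e_i$ is at most $3r$. Call $i$ \emph{heavy} if more than $|S|/(2G)$ members of $S$ have a point within distance $Ce_i$ of $x_i$.

Suppose that all indices are heavy. With probability at least $1-s\exp(-s)\ge1/2$, every $x_i$ is within distance $Ce_i$ of $Z$. Then $\res(x)\le3Cr$, $\res(y)\le(3C+1)r$ and $W_p(\tilde x,\tilde y)\le(6C+2)r$, so the first component answers with probability at least $1/2$.

Suppose now that $i$ is not heavy. With probability at least $s^{-3}$, we draw $e=e_i$, and $x$ and $y$ pick $x_i$ and $y_i$. Condition on this. The two points collide with probability at least $G^{-\eps/4}$. Consider the members with no point within distance $t$ of $x_i$. By Markov's inequality, more than $|S|/(2G)$ of them join the child of $x$ with probability at most $1/(2G)$. So $x$ and $y$ enter the same retained child with overall probability at least $G^{-\eps/4}/(2s^3)\ge G^{-\eps/2}$. This child has at most $|S|/G$ members, which completes the induction.

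The tree has depth $\Oh(\log n)$, and the sets at each level are disjoint. Taking $\Oh(n^{\eps/2}\log n)$ independent trees proves the claim.
\end{proof}

\subparagraph*{Persistence diagrams.}
Let $\partial(a)$ be the $\ell_1$ distance from a point $a$ of the plane to the diagonal. Collapse the diagonal to one point $*$, which gives the metric $\varrho(a,b)=\min\{\|a-b\|_1,\partial(a)+\partial(b)\}$. Pad diagrams of at most $s$ points to size $2s$ with copies of $*$. Up to normalisation and the choice of the planar norm, $W_p$ is then the usual distance between diagrams. To obtain~\eqref{eq:lsh}, draw $t'\in[0,t/2)$ uniformly, send the points with $\partial(a)\le t'$ to $*$, and send the others to their cells in a shifted grid of side $t$. Hence part 2) applies.

\subsection{Proof of Theorem~\ref{th:convex}}\label{sec:structure}
Let $w$ be a probability distribution whose support $S$ is a set of stored vectors. A \emph{filter} for $w$ with parameter $U$ consists of a distribution $\pi$ on at most $U$ indices and of functions $a_i:S\to[0,U]$ and $b_i:\Delta_N\to[0,U]$ such that:
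\begin{enumerate}[(F1)]
\item $\sum_xw(x)a_i(x)\le1$ for every $i$;
\item $\sum_i\pi_ib_i(y)=1$ for every $y\in\Delta_N$;
\item $\sum_i\pi_i\big(a_i(x)b_i(y)\big)^\omega\ge1+1/U$ whenever $x\in S$ and $x\sim y$.
\end{enumerate}
We also require that the functions $b_i$ can be stored and evaluated in $(m\log n)^{\Oh(1)}$ space and time. Sampling $i$ from $\pi$ plays the role of sampling a coordinate. The dichotomy that drives the data structure is the following.

\begin{lemma}\label{lm:dichotomy}
There are $R=\Oh(\theta^{-1}\log\log m)$ and $3\le U\le m^{\Oh(1)}$ such that, given $w$, a fast computation finds either a filter with parameter $U$, or a \emph{cluster}: a subset of $S$ of weight at least $1/2$ in which all pairs satisfy $x\sim_Rx'$.
\end{lemma}

We prove the lemma in Section~\ref{sec:dichotomy}. Choose $L=(m\log n)^{\Oh(1)}$ and $\ell=\lceil2U\ln(2L)\rceil$ so that
\[L^\theta\ge\max\{16U,\ \ell,\ 4\ln n,\ 4^{1/\eps}\}.\]
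Note that $(1+1/U)^\ell\ge2L$. The counterpart of one hash function is a \emph{trial}, described in Algorithm~\ref{alg:trial}. The functions $B_t$ are stored implicitly, as lists of factors.

\begin{algorithm}[ht]
\caption{A trial on a set $S$}\label{alg:trial}
\begin{algorithmic}[1]
\State $A_0(x)\gets1$ for all $x\in S$, and $B_0(y)\gets1$ for all $y\in\Delta_N$
\For{$t=1,\dots,\ell$}
  \If{$A_{t-1}$ is identically zero} $a\gets1$, $b\gets1$
  \Else
    \State Apply Lemma~\ref{lm:dichotomy} to the distribution proportional to $A_{t-1}$
    \If{it returns a cluster}
      \State Record one member of the cluster as a \emph{witness}
      \State $a\gets0$ on the cluster and $a\gets2$ outside it, $b\gets1$
    \Else\ draw $i$ from $\pi$ and set $a\gets a_i$, $b\gets b_i$
    \EndIf
  \EndIf
  \State $A_t\gets A_{t-1}\cdot a$, $B_t\gets B_{t-1}\cdot b$ \Comment{Zero values stay zero.}
\EndFor
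\State \Return the \emph{bucket} $\{x\in S:\max_tA_t(x)\ge L\}$
\end{algorithmic}
\end{algorithm}

The sum $\sum_xA_t(x)$ never increases, so the bucket has at most $\ell|S|/L\le|S|/L^{1-\theta}$ elements. A query $y$ \emph{opens} the trial if $\max_tB_t(y)\ge L^{1-11\theta}$. By (F2), $B_t(y)$ is a martingale with mean $1$. Hence $y$ opens the trial with probability at most $\ell/L^{1-11\theta}\le L^{-1+12\theta}$.

\begin{lemma}\label{lm:trial}
For all $x\in S$ and $y\sim x$, at least one of the following holds.
\begin{enumerate}[1)]
\item The bucket contains $x$ with probability at least $L^{-1+3\theta}$.
\item With probability at least $L^{-1-6\theta}$, either the trial records a witness $x'\sim_{R+1}y$, or its bucket contains $x$ and $y$ opens it.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $A_t=A_t(x)$ and $B_t=B_t(y)$. Let $\tau$ be the first $t$ such that $A_t\ge L$, or round $t+1$ finds a cluster containing $x$, or $t=\ell$. This is a stopping time, as the computation of Lemma~\ref{lm:dichotomy} is deterministic. Let $\mathcal G$ be the event that one of the first two conditions holds at time $\tau$.

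In each round up to $\tau$, the quantity $(A_tB_t)^\omega$ grows in conditional expectation by a factor of at least $1+1/U$. For a filter this is (F3), and for a cluster without $x$ the factor is $2^\omega$. Therefore,
\[\E\big[(A_\tau B_\tau)^\omega(1+1/U)^{-\tau}\big]\ge1.\]
Outside $\mathcal G$ we have $\tau=\ell$ and $A_\tau<L$. Since $\E B_\tau^\omega\le(\E B_\tau)^\omega=1$, this part contributes at most $1/2$. On $\mathcal G$ we have $A_\tau\le LU\le L^{1+\theta}/16$. It follows that
\[\E[B_\tau^\omega\one_{\mathcal G}]\ge\tfrac12(L^{1+\theta}/16)^{-\omega}\ge2L^{-1/2-2\theta}.\]
Let $\mathcal G_1$ be the event that $A_\tau\ge L$ and $B_\tau<L^{1-11\theta}$, and let $\mathcal G_2=\mathcal G\setminus\mathcal G_1$. One of the two contributes at least $L^{-1/2-2\theta}$ to the last expectation.

If it is $\mathcal G_1$, on which $B_\tau^\omega\le L^{1/2-5\theta}$, then $\Pr[\mathcal G_1]\ge L^{-1+3\theta}$ and 1) holds. If it is $\mathcal G_2$, then H\"older's inequality gives $\Pr[\mathcal G_2]^{1-\omega}\ge L^{-1/2-2\theta}$. In this case $\Pr[\mathcal G_2]\ge L^{-(1+4\theta)/(1-\theta)}\ge L^{-1-6\theta}$ and 2) holds.
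\end{proof}

The data structure is a tree whose root holds all $n$ vectors. A node holding a set $S$ with $|S|\le L$ is a leaf. At any other node we run two groups of independent trials on $S$:
\begin{enumerate}[1)]
\item $\lfloor L^{1-2\theta}\rfloor$ trials whose buckets are merged into one child, of size at most $|S|/L^\theta$;
\item $\lfloor L^{1+7\theta}\rfloor$ trials, each of which gives its bucket as a separate child.
\end{enumerate}
Empty children are omitted. At an internal node, a query $y$ checks whether $x'\sim_{R+1}y$ for each recorded witness $x'$, by solving a linear program. It then visits the merged child, and the children of the trials of the second group that it opens. At a leaf, it checks all the vectors. It returns the first vector that passes a check.

\begin{lemma}
If $x\sim y$ for a stored $x$, then the query returns a vector with probability at least $1-1/n$. The sets held by the nodes have total size at most $2n^{1+\eps}$, and every query visits at most $2n^\eps$ nodes in expectation.
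\end{lemma}
\begin{proof}
Consider a visited internal node that holds $x$. By Lemma~\ref{lm:trial}, except with probability $\exp(-L^\theta/2)\le n^{-2}$, the query finds a valid witness there or visits a child that holds $x$. The depth is at most $\log_2n$, which gives the first claim.

The other two claims follow by induction on the size of the set, from the inequalities
\[L^{-\theta(1+\eps)}+L^{1+7\theta}L^{-(1-\theta)(1+\eps)}\le\tfrac12\qquad\text{and}\qquad L^{-\theta\eps}+L^{19\theta}L^{-(1-\theta)\eps}\le\tfrac12 .\]
Here $L^{19\theta}$ bounds the expected number of opened trials in the second group. Each of the four terms is at most $1/4$, because $\eps=25\theta$ and $L^{\theta\eps}\ge4$.
\end{proof}

Building a node is fast, and visiting it takes $(m\log n)^{\Oh(1)}$ time. Running the construction with $\eps/2$ absorbs the powers of $\log n$, and Theorem~\ref{th:convex} follows.

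\section{Proof of Lemma~\ref{lm:dichotomy}}\label{sec:dichotomy}
Throughout this section, $\E$ and $\Pr$ refer to a vector $x$ drawn from $w$, and ``filter'' means a filter with parameter $m^{\Oh(1)}$.

\subsection{Moving towards the mean}
A \emph{nested family} assigns a non-empty small polytope $F_k(x)\subseteq\R^M$ to each $x\in\Delta_N$ and $0\le k\le m$, so that
\[F_k(x)\subseteq F_{k+1}(y)\quad\text{whenever }x\sim y.\]
The description of $F_k(x)$ must be computable from $k$ and $x$ in $(m\log n)^{\Oh(1)}$ time and space. One can think of $F_k(x)$ as the set of places reachable from $x$ in $k$ steps. The next lemma says that, unless there is a filter, two more steps allow us to control a higher moment while almost keeping the mean.

\begin{lemma}\label{lm:step}
Let $F$ be a nested family in $[0,\Gamma]^M$ and let $\beta,\xi\in(0,1)$, where $\Gamma$, $\Lambda$, $1/\beta$ and $1/\xi$ are at most $m^{\Oh(1)}$. Suppose that vectors $u(x)\in F_k(x)$, for $x\in S$, satisfy $\E\,\Phi_{\beta,\Lambda}(u_i)\le1$ for all $i$. A fast computation finds either a filter, or vectors $v(x)\in F_{k+2}(x)$ such that, for all $i$,
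\[\E\,\Phi_{\beta',\Lambda/4}(v_i)\le1+\xi\qquad\text{and}\qquad\E v_i\ge\E u_i-\xi .\]
\end{lemma}
\begin{proof}
Let $\xi'=\beta'\xi$. For $v\in[0,\Gamma]^M$ and $1\le i\le M$, put
\[h_i(v)=\beta'\big(\Phi_{\beta',\Lambda/4}(v_i)-1\big)\qquad\text{and}\qquad h_{M+i}(v)=\E u_i-v_i.\]
Apply Lemma~\ref{lm:mw}, with accuracy $\xi'$, to the $2M$ functions $\E\,h_j(v(x))$ on the set $\prod_{x\in S}F_{k+2}(x)$. Each minimisation splits into $|S|$ separate ones, so this is fast. The first outcome gives the required vectors. The second gives $\alpha\in\Delta_{2M}$ such that
\[H=\sum_j\alpha_jh_j\qquad\text{and}\qquad\val(x)=\min_{v\in F_{k+2}(x)}H(v)\qquad\text{satisfy}\qquad\E\,\val\ge\xi'/2.\]
We turn this outcome into a filter.

Let $G=\min\{\Lambda/4,\Gamma^{(1-\beta')/\beta'}\}$. By~\eqref{eq:phi}, for $v\in[0,\Gamma]^M$ we have $H(v)=\max_{g\in[0,G]^M}\mathcal L(v,g)$, where
\[\mathcal L(v,g)=\sum_{i=1}^M\alpha_i\big(g_iv_i-(1-\beta')g_i^{1/(1-\beta')}-\beta'\big)+\sum_{i=1}^M\alpha_{M+i}(\E u_i-v_i).\]
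For $y\in\Delta_N$, let $g(y)\in[0,G]^M$ maximise $\min_{v\in F_{k+1}(y)}\mathcal L(v,g)$, with ties broken by a fixed rule. Computing $g(y)$ does not require access to $S$. The function $\mathcal L$ is affine in $v$ and concave in $g$, so by the minimax theorem this maximum equals the minimum of $H$ over $F_{k+1}(y)$. If $x\sim y$, then $u(x)\in F_{k+1}(y)\subseteq F_{k+2}(x)$, and therefore
\begin{equation}\label{eq:dual}
\mathcal L(u(x),g(y))\ge\val(x).
\end{equation}
For $1\le i\le M$, define $a_i(x)=\Phi_{\beta,\Lambda}(u_i(x))$ and $b_i(y)=g_i(y)^{1/(1-\beta')}$. Also define
\[e(x)=\val(x)-\lambda_1\sum_{i=1}^M\alpha_i(a_i(x)-1)-\sum_{i=1}^M\alpha_{M+i}(\E u_i-u_i(x)).\]
Since $\E a_i\le1$, we have $\E e\ge\xi'/2$. Inequality~\eqref{eq:dual} and Lemma~\ref{lm:pointwise} show that, whenever $x\sim y$,
\begin{equation}\label{eq:gain}
\lambda\sum_{i=1}^M\alpha_i\Big(\big(a_i(x)b_i(y)\big)^\omega-1-\omega(b_i(y)-1)\Big)\ge e(x).
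\end{equation}

The gain $e(x)$ is positive only on average. We share it among all $x$ by adding an index $0$. Note that $a_i\le\Lambda\Gamma/\beta$ and $b_i=g_i\cdot g_i^{\beta'/(1-\beta')}\le\Lambda\Gamma$. So some $1\le V\le m^{\Oh(1)}$ bounds all of $a_i$, $b_i$ and $|e|$. Let $\gamma=c_0\xi'/V^2$ for a small absolute constant $c_0>0$. Set $\pi_i=\gamma\lambda\alpha_i$ for $1\le i\le M$, let $\pi_0=1-\sum_{i\ge1}\pi_i\ge1/2$, and put
\[a_0(x)=1-\frac{\gamma(e(x)-\E e)}{\omega\pi_0},\qquad b_0(y)=1-\frac1{\pi_0}\sum_{i=1}^M\pi_i(b_i(y)-1).\]
Both numbers are within $8\gamma V\le1/2$ of $1$, and (F1) and (F2) hold by construction. Taylor's formula gives $(a_0b_0)^\omega\ge1+\omega(a_0-1)+\omega(b_0-1)-\Oh(\gamma^2V^2)$. Together with~\eqref{eq:gain}, for $x\sim y$ this yields
\begin{align*}
\sum_{i=0}^M\pi_i(a_ib_i)^\omega&\ge1+\sum_{i=1}^M\pi_i\big((a_ib_i)^\omega-1-\omega(b_i-1)\big)-\gamma(e(x)-\E e)-\Oh(\gamma^2V^2)\\
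&\ge1+\gamma\,\E e-\Oh(\gamma^2V^2)\ \ge\ 1+\gamma\xi'/4,
\end{align*}
which is (F3).
\end{proof}

Exact convex optimisation is not needed above. The non-linear terms that we optimise are univariate, with domain and slope bounded by $m^{\Oh(1)}$. We can replace them with piecewise linear functions with $m^{\Oh(1)}$ pieces, which turns each optimisation into a small linear program. The resulting error in~\eqref{eq:dual} can be made much smaller than $\xi'$, and it is subtracted from $e$. The slack in (F3) likewise allows us to round the values $a_i$ down, and to round $b_1,\dots,b_M$ before defining $b_0$. All numbers then have $(m\log n)^{\Oh(1)}$ bits.

We now iterate the lemma, raising the exponent $1/\beta$ from about $1+1/\log m$ to about $\log m$. This is the source of the double logarithm.

\begin{lemma}\label{lm:smooth}
Let $\eta\in(0,1)$ be a constant and $m^{-\Oh(1)}\le\zeta\le1/2$. Let $F$ be a nested family in $[0,1]^M$, let $u(x)\in F_0(x)$ for $x\in S$, and let $\mu=\E u$. For some $k_0=\Oh(\theta^{-1}\log\log m)$, a fast computation finds either a filter, or vectors $v(x)\in F_{k_0}(x)$ such that, for all $i$,
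\[\E v_i\ge\mu_i-\zeta\qquad\text{and}\qquad\Pr[v_i>(1+\eta)\mu_i+\zeta]\le\zeta.\]
\end{lemma}
\begin{proof}
Let $\Gamma=2/\zeta$ and $\iota=\eta/(10\ln\Gamma)$. Set $\beta_0=1-\iota$ and $\beta_{j+1}=\beta_j'$, and let $J$ be the first index with $\beta_J\le\iota$. While $\beta_j\ge1/2$, each step multiplies $1-\beta_j$ by $1+\theta$. Afterwards, each step multiplies $\beta_j$ by $1-\theta$. Hence $J=\Oh(\theta^{-1}\log\log m)$. Put
\[\xi=\frac{\eta\zeta}{10J},\qquad\Lambda_j=\frac{4^{J-j}}\zeta,\qquad\kappa_j=e^{\eta/10}(1+\xi)^j\le e^{\eta/5}.\]
Unless a filter is found, we construct $u^j(x)\in F_{2j}(x)$ for $j=0,\dots,J$ such that, for all $i$,
\begin{equation}\label{eq:inv}
\E\,\Phi_{\beta_j,\Lambda_j}\Big(\frac{u_i^j+\zeta}{\kappa_j(\mu_i+\zeta)}\Big)\le1\qquad\text{and}\qquad\E u_i^j\ge\mu_i-4j\xi .
\end{equation}

The variable $(u_i+\zeta)/(\mu_i+\zeta)$ has mean $1$ and is at most $\Gamma$. Its moment of order $1/\beta_0$ is therefore at most $\Gamma^{1/\beta_0-1}=\kappa_0^{1/\beta_0}$, so we can take $u^0=u$.

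For the inductive step, transform the family by $v_i\mapsto(v_i+\zeta)/(\kappa_j(\mu_i+\zeta))$. The result is a nested family in $[0,\Gamma]^M$, and we apply Lemma~\ref{lm:step} to it. By convexity, $\Phi(t/(1+\xi))\le\Phi(t)/(1+\xi)$ for every truncated power $\Phi$, which gives the first part of~\eqref{eq:inv} for $j+1$. The second part follows from $\kappa_j(\mu_i+\zeta)\le4$.

Let $v=u^J$ and $k_0=2J$. The bound on the mean holds since $4J\xi\le\zeta$. We have $\Phi_{\beta_J,\Lambda_J}(\zeta^{-\beta_J})=1/\zeta$ and $\zeta^{-\beta_J}\le e^{\eta/10}$. By Markov's inequality, with probability at least $1-\zeta$,
\[v_i+\zeta\le e^{3\eta/10}(\mu_i+\zeta)\le(1+\eta)(\mu_i+\zeta).\qedhere\]
\end{proof}

We will use the lemma in a form where only half of the vectors have a starting position.

\begin{corollary}\label{cor:smooth}
Let $\eta,\zeta$ be as above and $k\le m/2$. Let $Z\subseteq[0,1]^M$ be a small polytope and $\psi:Z\to\Delta_N$ an affine map. Suppose that $w(S')\ge1/2$ and that for each $x\in S'$ we are given $z(x)\in Z$ with $\psi(z(x))\sim_kx$. Let $\bar z=\E[z\mid S']$. For some $k_0=\Oh(\theta^{-1}\log\log m)$, a fast computation finds either a filter, or a set $S''\subseteq S$ with $w(S'')\ge1-\zeta$ and vectors $z'(x)\in Z$, for $x\in S''$, such that
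\[\psi(z'(x))\sim_{k+k_0}x,\qquad z'(x)\le(1+\eta)\bar z+\zeta,\qquad\E[z'\mid S'']\ge\bar z/2-\zeta.\]
\end{corollary}
\begin{proof}
Let $F_j(x)\subseteq[0,1]^{M+1}$ be the convex hull of the point $(\mathbf0,1)$ and of the set $\{(z,0):z\in Z,\ \psi(z)\sim_{k+j}x\}$. Homogenising the inequalities of the latter set gives a small description of $F_j(x)$, even if that set is empty. So $F$ is a nested family. Let $u(x)=(z(x),0)$ on $S'$ and $u(x)=(\mathbf0,1)$ elsewhere. Then $\E u=(w_0\bar z,1-w_0)$, where $w_0=w(S')$.

Apply Lemma~\ref{lm:smooth} with $\eta'=\eta/8$ and $\zeta'=\eta'\zeta/(M+2)$. Let $S''$ consist of those $x$ for which all $M+1$ upper bounds on $v(x)$ hold, so that $w(S'')\ge1-(M+1)\zeta'$. For $x\in S''$, write $v(x)=(\chi z'(x),1-\chi)$. The bound on the last coordinate gives $\chi\ge w_0-\eta'/2-\zeta'\ge w_0(1-3\eta')>0$. Consequently, $z'(x)\in Z$, $\psi(z'(x))\sim_{k+k_0}x$, and
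\[z'(x)\le\frac{(1+\eta')w_0\bar z+\zeta'}{w_0(1-3\eta')}\le(1+\eta)\bar z+\zeta.\]
Finally, $\E[z'\mid S'']\ge\E[\chi z'\one_{S''}]\ge w_0\bar z-(M+2)\zeta'\ge\bar z/2-\zeta$.
\end{proof}

\subsection{Finding a cluster}
Coordinatewise closeness does not imply nearness: under the bottleneck distance, an arbitrarily small surplus of mass may have to travel far. We therefore proceed in two stages. The first stage moves most vectors into a region where the relation behaves like a norm. The second stage shows that they are close in that norm. Both stages use Corollary~\ref{cor:smooth}, and we stop as soon as it returns a filter.

The corollary remains true if $k_0$ is increased, and the value it needs depends only on $\theta$, $\eta$ and $\zeta$. As long as $3k_0\le m$, all our choices of $1/\zeta$ are bounded by a fixed power of $m$. We can thus use one value $k_0=\Oh(\theta^{-1}\log\log m)$ throughout.

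\subparagraph*{First stage.}
We begin by removing outliers. Start with $S_0=S$, and let $t_i=\max_{x\in S_0}x_i$. While some $i$ has $t_i>8m^2\,\E[x_i\one_{S_0}]$, delete from $S_0$ all $x$ with $x_i>t_i/2$ and update the maxima. One such deletion removes weight less than $1/(4m^2)$ and at least halves $t_i$. There are at most $N(m+1)\le2m^2$ deletions, so at the end $w(S_0)\ge1/2$. Let $\nu=\E[x\mid S_0]\in\Delta_N$. Then $\nu_i\ge t_i/(8m^2)$ for all $i$.

Let $Z$ be the polytope $\{x\in\Delta_N:x\le t\}$, written in the coordinates $x_i/t_i$ for $t_i>0$, and let $\psi$ undo this scaling. Apply Corollary~\ref{cor:smooth} to the vectors of $S_0$ themselves, with $k=0$, $\eta=1/2$ and $\zeta=1/(32m^2)$. Here $\bar z\ge4\zeta$. We obtain a set $S_1$ with $w(S_1)\ge63/64$ and vectors $f(x)\in\Delta_N$, for $x\in S_1$, such that
\begin{equation}\label{eq:first}
f(x)\sim_{k_0}x,\qquad f(x)\le2\nu,\qquad\E[f\mid S_1]\ge\nu/4.
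\end{equation}

\subparagraph*{Second stage.}
Define
\[T=\{v\in\R^N:\ \nu+v\in\Delta_N,\ \ \nu-v\in\Delta_N,\ \ \nu+v\sim_{3k_0}\nu-v\}.\]
This is a small polytope, symmetric about the origin. It serves as a unit ball near $\nu$.

\begin{observation}\label{obs:norm}
Let $x,y\in\Delta_N$.
\begin{enumerate}[1)]
\item If $x\sim_{3k_0}y$ and $x,y\le2\nu$, then $x-y\in4T$.
\item If $x-y\in T/8$ and $y\ge\nu/8$, then $x\sim_{3k_0}y$.
\end{enumerate}
\end{observation}
\begin{proof}
By convexity and reflexivity, mixing the same vector of $\Delta_N$ into both sides, in the same proportion, preserves $\sim_{3k_0}$. For 1), the vector $z=2\nu-(x+y)/2$ lies in $\Delta_N$, and $(x+z)/2$ and $(y+z)/2$ are equal to $\nu\pm(x-y)/4$. For 2), we have $(x+y)/2=(\nu+15z)/16$ for some $z\in\Delta_N$. With $v=8(x-y)\in T$, we get $x=((\nu+v)+15z)/16$ and $y=((\nu-v)+15z)/16$.
\end{proof}

For $\sigma\ge0$, let $D_\sigma=16T+\sigma[-1,1]^N$. For $c\in S_1$, let $\sigma(c)$ be the least $\sigma$ such that
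\[S_2=\{x\in S_1:f(x)-f(c)\in D_\sigma\}\]
has weight at least $31/32$. We have $\sigma(c)\le1$, and we can compute $\sigma(c)$ by solving one linear program for each $x$.

\begin{lemma}\label{lm:contract}
Given $c\in S_1$, a fast computation finds a filter, or a vector $c'\in S_1$ with $\sigma(c')\le\sigma(c)/64$. If $\sigma(c)=0$, it finds a filter or a cluster with $R=10k_0$.
\end{lemma}
\begin{proof}
Let $\sigma=\sigma(c)$, let $S_2$ be the corresponding set, and let $\bar f=\E[f\mid S_2]$. By~\eqref{eq:first},
\[\bar f\ge\E[f\mid S_1]-2\nu\cdot w(S_1\setminus S_2)/w(S_1)\ge\nu/8.\]
The small polytope $Q=\{y\in\Delta_N:y\le2\nu,\ y-f(c)\in D_\sigma\}$ contains $f(x)$ for every $x\in S_2$. Take the slacks of the inequalities in its description as new coordinates. This represents $Q$ as $\psi(Z)$, where $\psi$ is affine and $Z$ is a bounded intersection of the non-negative orthant of $\R^M$ with an affine subspace. Rescale so that the maximum of each coordinate on $Z$ is $0$ or $1$. By averaging $M$ maximisers, we get $z^\circ\in Z$ with $z^\circ_i\ge1/M$ for every coordinate that is not identically zero.

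For $x\in S_2$, choose $z(x)\in Z$ with $\psi(z(x))=f(x)$, so that $\psi(\bar z)=\bar f$. Apply Corollary~\ref{cor:smooth} with $k=k_0$, $\eta=1/512$ and $\zeta=\eta/M$. We obtain a set $S_3$ with $w(S_3)\ge63/64$ and vectors $z'(x)\le(1+\eta)\bar z+\eta z^\circ$ for $x\in S_3$. Their images $f'(x)=\psi(z'(x))$ lie in $Q$ and satisfy $f'(x)\sim_{2k_0}x$. The vector
\[z''=\frac{(1+\eta)\bar z+\eta z^\circ-z'(x)}{2\eta}\]
is non-negative and is an affine combination of points of $Z$, so it belongs to $Z$. We have $z'(x)-\bar z=\eta(\bar z-z'')+\eta(z^\circ-z'')$, and differences of points of $Q$ lie in $2D_\sigma$. Hence
\begin{equation}\label{eq:second}
f'(x)-\bar f\in4\eta D_\sigma=T/8+(\sigma/128)[-1,1]^N\qquad\text{for all }x\in S_3.
\end{equation}

For $x\in S_1\cap S_3$, we have $f(x)\sim_{3k_0}f'(x)$, and both vectors are at most $2\nu$. By part 1) of Observation~\ref{obs:norm}, $f(x)-f'(x)\in4T$. Together with~\eqref{eq:second}, this shows that $f(x)-f(c')\in D_{\sigma/64}$ for all $x,c'\in S_1\cap S_3$. Since $w(S_1\cap S_3)\ge31/32$, every such $c'$ has $\sigma(c')\le\sigma/64$.

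If $\sigma=0$, then~\eqref{eq:second} and part 2) of Observation~\ref{obs:norm} give $f'(x)\sim_{3k_0}\bar f$. Thus $x\sim_{5k_0}\bar f$ for all $x\in S_3$, and $S_3$ is a cluster.
\end{proof}

We start with any $c\in S_1$ and apply Lemma~\ref{lm:contract} repeatedly. Each value $\sigma(c)$ is the optimum of a linear program built from $T$ and two values of $f$, which do not change during this process. It is therefore either zero or at least $2^{-(m\log n)^{\Oh(1)}}$. After $(m\log n)^{\Oh(1)}$ applications we have a filter or a cluster, and Lemma~\ref{lm:dichotomy} is proved.

\section{Proof of Fact~\ref{fact:lower}}\label{sec:lower}
We work with vectors $u\in\{0,\dots,H\}^s$. The map $u\mapsto\{3Hi+u_i:1\le i\le s\}$ turns their $\ell_\infty$ distance into the bottleneck distance on $\Oh(sH)$ points of a line.

For $s=n^{o(1)}$, our first solution on this ground set fits the model. Indeed, take $\eps$ small and stop the recursion at sets of size $n^{3\eps}$. The $\Oh(n^{1-2\eps})$ internal nodes form the router, the leaves and the witnesses form the lists, and the expected cost is $\Oh(n^{4\eps})$.

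\subparagraph*{The hard distribution.}
Let $\vartheta=\delta/(8K+8)$, and let $C$ be a large constant depending on $\vartheta$. Put $\tau_j=2^{-C^j}$, and let $H=\Omega(\log\log s)$ be the largest integer with $\tau_H\ge s^{-1/3}$. Consider a random pair that takes each of the values $(j,j-1)$ and $(j-1,j)$ with probability $\tau_j$, for $1\le j\le H$, and is $(0,0)$ otherwise. Let $(X,Y)$ consist of $s$ independent such pairs. Then $\|X-Y\|_\infty\le1$, and $X$ and $Y$ have the same distribution $\mu$.

\begin{lemma}\label{lm:hyper}
For all sets $A,Q$, we have $\Pr[X\in A,\ Y\in Q]\le(\mu(A)\mu(Q))^{1-\vartheta}$.
\end{lemma}
\begin{proof}
Let $q=1/(1-\vartheta)\in(1,2]$. We prove that $\E f(X)g(Y)\le\|f\|_q\|g\|_q$ for all $f,g$. Such an inequality tensorises~\cite{OD}, so we may assume that there is one coordinate. Then $\mu(0)\ge1/2$, and $\tau_j\le\mu(j)\le2\tau_j$ for $j\ge1$.

Suppose first that $f$ and $g$ have mean $0$ and norm $1$. Then $|f(j)|\le\mu(j)^{\vartheta-1}$ for $j\ge1$. Since the mean is zero, $|f(0)|\le\kappa$, where $\kappa=4\sum_{j\ge1}\tau_j^\vartheta$. The same bounds hold for $g$, so
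\[|\E f(X)g(Y)|\le\kappa^2+2\kappa\tau_1^\vartheta+2\sum_{j\ge2}\tau_j^\vartheta/\tau_{j-1}\le q-1\]
if $C$ is large enough. For general $f$ and $g$, it follows that
\[\E f(X)g(Y)\le\E f\,\E g+(q-1)\|f-\E f\|_q\|g-\E g\|_q.\]
We conclude by the Cauchy--Schwarz inequality and the bound $(\E f)^2+(q-1)\|f-\E f\|_q^2\le\|f\|_q^2$, which holds for $1<q\le2$~\cite{RX}.
\end{proof}

\subparagraph*{The lower bound.}
Draw the stored vectors $x^1,\dots,x^n$ independently from $\mu$, and let $r=1$. Draw a uniform index $I$, and draw the query $y$ from the distribution of $Y$ given $X=x^I$. For $i\ne I$, the vectors $x^i$ and $y$ are independent. They are at distance less than $H$ with probability at most $(1-\tau_H/2)^s=o(1/n)$. So an index with factor below $H$ must choose a list containing $x^I$ with probability at least $2/3-o(1)$. We show that this probability is $o(1)$.

Condition on the random bits of the index. For each value of the router, let $Q_j$ be the set of queries that choose the $j$-th list, and let
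\[A_j=\big\{x:\Pr[Y\in Q_j\mid X=x]>\max\{n^{\delta/2}\mu(Q_j),\ n^{-K-1}\}\big\}.\]
We bound the maximum from below by a weighted geometric mean and apply Lemma~\ref{lm:hyper}:
\[\mu(A_j)\big(n^{\delta/2}\mu(Q_j)\big)^{1-\vartheta}n^{-(K+1)\vartheta}\le(\mu(A_j)\mu(Q_j))^{1-\vartheta}.\]
If $Q_j$ is empty, then so is $A_j$. Otherwise, this inequality and the choice of $\vartheta$ give $\mu(A_j)\le n^{-K-1}$.

Call a vector \emph{bad} for the router if it lies in some $A_j$. The bad vectors have measure at most $1/n$. Let $k=\lceil n^{1-\delta}\rceil$. For a fixed router, at least $k$ stored vectors are bad with probability at most $1/k!$. There are at most $2^{k+1}$ routers, so $x^I$ is bad for the actual router with probability at most $2^{k+1}/k!+k/n=o(1)$.

Let $L_j$ be the $j$-th list. Averaging also over the random bits, we find that the probability that $x^I$ is not bad and lies in a chosen list is at most
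\[\frac1n\,\E\sum_j|L_j|\big(n^{\delta/2}\mu(Q_j)+n^{-K-1}\big)\le n^{-\delta/2}+\frac1n.\]
Here we used that $\E\sum_j|L_j|\mu(Q_j)$ is the expected cost of an independent query drawn from $\mu$, and so is at most $n^{1-\delta}$. The approximation factor is therefore at least $H=\Omega(\log\log s)$.

\begin{thebibliography}{99}
\small

\bibitem{AK} T.~D. Ahle and J.~B.~T. Knudsen. Subsets and supermajorities: Optimal hashing-based set similarity search. In {\em FOCS}, 2020.

\bibitem{ACP} A.~Andoni, D.~Croitoru, and M.~P\u{a}tra\c{s}cu. Hardness of nearest neighbor under L-infinity. In {\em FOCS}, 2008.

\bibitem{AIK} A.~Andoni, P.~Indyk, and R.~Krauthgamer. Earth mover distance over high-dimensional spaces. In {\em SODA}, 2008.

\bibitem{ALRW} A.~Andoni, T.~Laarhoven, I.~Razenshteyn, and E.~Waingarten. Optimal hashing-based time--space trade-offs for approximate near neighbors. In {\em SODA}, 2017.

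\bibitem{ANN} A.~Andoni, A.~Naor, and O.~Neiman. Impossibility of sketching of the 3D transportation metric with quadratic cost. In {\em ICALP}, 2016.

\bibitem{ANNRW} A.~Andoni, A.~Naor, A.~Nikolov, I.~Razenshteyn, and E.~Waingarten. Data-dependent hashing via nonlinear spectral gaps. In {\em STOC}, 2018.

\bibitem{AR} A.~Andoni and I.~Razenshteyn. Optimal data-dependent hashing for approximate near neighbors. In {\em STOC}, 2015.

\bibitem{AN} A.~Andoni and N.~Shekel Nosatzki. Embeddings into similarity measures for nearest neighbor search. In {\em FOCS}, 2025.

\bibitem{AHK} S.~Arora, E.~Hazan, and S.~Kale. The multiplicative weights update method: a meta-algorithm and applications. {\em Theory of Computing}, 8:121--164, 2012.

\bibitem{Bao} Y.~Bao, A.~Baweja, N.~Menand, E.~Waingarten, N.~White, and T.~Zhang. Average-distortion sketching. arXiv:2411.05156, 2024.

\bibitem{Cha} M.~Charikar. Similarity estimation techniques from rounding algorithms. In {\em STOC}, 2002.

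\bibitem{DIIM} M.~Datar, N.~Immorlica, P.~Indyk, and V.~S. Mirrokni. Locality-sensitive hashing scheme based on $p$-stable distributions. In {\em SoCG}, 2004.

\bibitem{Fasy} B.~T. Fasy, X.~He, Z.~Liu, S.~Micka, D.~L. Millman, and B.~Zhu. Approximate nearest neighbors in the space of persistence diagrams. arXiv:1812.11257, 2018.

\bibitem{GKRS} G.~Gourdel, T.~Kociumaka, J.~Radoszewski, and T.~Starikovskaya. Approximating longest common substring with $k$ mismatches: Theory and practice. In {\em CPM}, 2020. arXiv:2004.13389.

\bibitem{Gross} L.~Gross. Logarithmic Sobolev inequalities. {\em American Journal of Mathematics}, 97(4):1061--1083, 1975.

\bibitem{Indyk} P.~Indyk. On approximate nearest neighbors under $\ell_\infty$ norm. {\em Journal of Computer and System Sciences}, 63(4):627--638, 2001.

\bibitem{IM} P.~Indyk and R.~Motwani. Approximate nearest neighbors: Towards removing the curse of dimensionality. In {\em STOC}, 1998.

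\bibitem{IT} P.~Indyk and N.~Thaper. Fast image retrieval via embeddings. In {\em Workshop on Statistical and Computational Theories of Vision}, 2003.

\bibitem{JWZ} R.~Jayaram, E.~Waingarten, and T.~Zhang. Data-dependent LSH for the Earth Mover's Distance. In {\em STOC}, 2024. arXiv:2403.05041.

\bibitem{KP} M.~Kapralov and R.~Panigrahy. NNS lower bounds via metric expansion for $\ell_\infty$ and EMD. In {\em ICALP}, 2012.

\bibitem{Naor} A.~Naor. An average John theorem. {\em Geometry \& Topology}, 25(4):1631--1717, 2021.

\bibitem{OD} R.~O'Donnell. {\em Analysis of Boolean Functions}, Chapters 9--10. Cambridge University Press, 2014.

\bibitem{PTW} R.~Panigrahy, K.~Talwar, and U.~Wieder. Lower bounds on near neighbor search via metric expansion. In {\em FOCS}, 2010.

\bibitem{RX} \'E.~Ricard and Q.~Xu. A noncommutative martingale convexity inequality. {\em Annals of Probability}, 44(2):867--882, 2016.

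\bibitem{Villani} C.~Villani. {\em Optimal Transport: Old and New}. Springer, 2009.

\end{thebibliography}

\end{document}
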